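\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{\ \rule{4pt}{4pt}\medskip}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\begin{center}
{\LARGE\bf Closed currents and entropy\\[2mm] on non-K\"ahler manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
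{\bf Abstract}\\
A non-zero closed positive current $\Theta$ is an {\bf eigencurrent}
of a holomorphic map $f$ if $f_*\Theta=c\,\Theta$. Let $f$ be a
holomorphic self-map of a compact complex $m$-manifold, with
topological entropy $h$. We prove that the largest eigenvalue $c$ is
$e^h$. This extends the Gromov--Yomdin theorem to all compact complex
manifolds. We also prove that, when $h>0$, there is an eigencurrent of
bidimension $(1,1)$ with $c\ge e^{h/m}$. It follows that on a manifold
with a pluriclosed metric the action on Aeppli cohomology decides
whether the entropy is positive, and all holomorphic flows have zero
entropy.
\end{quote}

{\small\tableofcontents}

\section{Introduction}

\subsection{Entropy of holomorphic maps}

Let $f$ be a holomorphic self-map of a compact complex manifold $X$,
and $h(f)$ its topological entropy. When $X$ is K\"ahler, the theorem
of Gromov and Yomdin (\cite{Gr1}, \cite{Yo}) says that $e^{h(f)}$ is
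the spectral radius of $f^*$ on cohomology. By the
Khovanskii--Teissier inequalities (\cite{Gr3}), positivity of the
entropy is then visible already on $H^{1,1}(X)$. Most of higher
dimensional holomorphic dynamics relies on these two facts.

Both are false without the K\"ahler assumption. If
$\Gamma\subset SL_2(\C)$ is a cocompact lattice, the diagonal subgroup
acts on $SL_2(\C)/\Gamma$ as a holomorphic Anosov flow (\cite{Gh}).
This gives automorphisms of positive entropy which are isotopic to the
identity. The problem, therefore, is to find what replaces cohomology
on a general compact complex manifold, and to find conditions under
which cohomology still suffices.

Only special classes seem to have been treated. Gromov dealt with Hopf
manifolds in \cite{Gr1}. Cantat showed that a surface with an
automorphism of positive entropy is K\"ahler (\cite{Ca}). Vu
(\cite{Vu}) extended the entropy bound of Dinh and Sibony (\cite{DS}),
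which covers meromorphic maps, to manifolds having a Hermitian form
$\omega$ with $dd^c(\omega^k)=0$ for all $k$. For an arbitrary $X$ one
has the results of smooth dynamics, notably Kozlovski's integral
formula (\cite{Ko}).

We show that both facts hold on every compact complex manifold, once
cohomology is replaced by the cone of closed positive currents.

\begin{theorem}\label{main1}
Let $f$ be a holomorphic self-map of a compact connected complex
manifold. Then $e^{h(f)}$ is the largest number $c$ such that
$f_*\Theta=c\,\Theta$ for some non-zero closed positive current
$\Theta$.
\end{theorem}

\pf Corollary \ref{formula}.\epf

\begin{theorem}\label{main2}
In the same setting, let $m$ be the complex dimension, and suppose that
$h(f)>0$. Then there is a non-zero closed positive current $\Theta$ of
bidimension $(1,1)$ with $f_*\Theta=c\,\Theta$ and $c\ge e^{h(f)/m}$.
\end{theorem}

\pf Corollary \ref{curves}.\epf

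The exponent $1/m$ is optimal, as endomorphisms of $\C P^m$ show.

\subsection{Entropy and special Hermitian metrics}

We normalize $d^c$ by $dd^c=2\sqrt{-1}\,\partial\bar\partial$.

\begin{definition}
A Hermitian form $\omega$ is {\bf pluriclosed} (or {\bf SKT}) when
$dd^c\omega=0$. We call it {\bf plurinegative} when $dd^c\omega$ is
non-positive on each complex 2-plane. The {\bf Aeppli cohomology}
$H^{p,p}_A(X)$ is the space of real $dd^c$-closed $(p,p)$-forms,
modulo the $(p,p)$-parts of exact real forms.
\end{definition}

Every compact surface has a pluriclosed metric (\cite{Ga}), and so do
products of surfaces and their submanifolds. The form
$\omega=|z|^{-2}dd^c|z|^2$ on a classical Hopf manifold is
plurinegative, because $dd^c\omega=-(dd^c\log|z|^2)^2$.

The higher powers of a pluriclosed form are usually not $dd^c$-closed.
Thus the volume of the graph of $f$ is not a cohomological quantity,
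and Gromov's argument does not apply. Theorem \ref{main2} removes the
need for these powers.

\begin{theorem}\label{main3}
Let $X$ be a compact connected complex $m$-manifold with a pluriclosed
metric, $f$ a holomorphic self-map, and $\lambda_p$ the spectral radius
of $f^*$ on $H_A^{p,p}(X)$. Then
\[
\log^+\lambda_1\le h(f)\le m\log^+\lambda_1 .
\]
If $m\le3$, then $h(f)=\log\max_p\lambda_p$.
\end{theorem}

\pf Corollary \ref{skt}.\epf

\begin{theorem}\label{main4}
Let $X$ be a compact complex manifold with a pluriclosed or
plurinegative metric. Then all elements of the identity component
$\Aut^0(X)$ have zero entropy.
\end{theorem}

\pf Corollary \ref{flows}.\epf

We do not know whether the equality in Theorem \ref{main3} holds for
$m\ge4$, or whether Aeppli cohomology can be replaced there by de Rham
cohomology. Meromorphic maps are not considered in this paper.

\subsection{Closed currents and bounded primitives}

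An eigencurrent with eigenvalue $e^{h(f)}$ is obtained by averaging the
direct images of a smooth form, as one does in the K\"ahler case
(\cite{Si}). To see that there are no larger eigenvalues, we extend
Yomdin's bound on volume growth from submanifolds to closed positive
currents (Theorem \ref{yomdincurrents}). Such currents cannot be
parametrized. Instead, we apply the integration by parts of Chern,
Levine and Nirenberg (\cite{CLN}) repeatedly along an orbit.

Theorem \ref{main2} is proved by duality. If currents of bidimension
$(1,1)$ grow slowly, the Hahn--Banach argument of Sullivan and
Harvey--Lawson (\cite{Su}, \cite{HL}) bounds a weighted sum $g$ of
pullbacks of $\omega$ by $2\omega+d\xi$. The point is that $\xi$ is
bounded with respect to $g$ itself, and this is enough to control all
powers of $g$ (Proposition \ref{primitive}).

For Theorem \ref{main4} we use Verbitsky's observation (\cite{Ve}) that
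area with respect to a plurinegative metric is superharmonic in
holomorphic families of curves. We apply it to closed currents.

\section{Eigencurrents and topological entropy}

\subsection{Growth of currents: definitions and basic results}

Throughout, $X$ is a compact connected complex $m$-manifold with
complex structure $I$ and Hermitian form $\omega$. The map
$f:X\to X$ is holomorphic, and $h=h(f)$. The letter $C$ denotes
constants which may change from line to line.

\begin{definition}
For real $2p$-forms, write $\alpha\le\beta$ if $\beta-\alpha$ is
non-negative on every complex $p$-plane in $TX$. A {\bf positive
current of bidimension $(p,p)$} is a linear functional $\Theta$ on
smooth real $2p$-forms such that $\Theta(\alpha)\ge0$ whenever
$\alpha\ge0$. Its {\bf mass} is $\Theta(\omega^p)$. It is {\bf closed}
if it vanishes on exact forms. The cone of closed positive currents of
bidimension $(p,p)$ is denoted by $\cC_p$.
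\end{definition}

\begin{remark}
These are the strongly positive currents of the usual terminology. The
relation $\alpha\le\beta$ involves only the $(p,p)$-parts, and it is
preserved by holomorphic pullbacks. Hence
$(f_*\Theta)(\alpha):=\Theta(f^*\alpha)$ defines a map
$\cC_p\to\cC_p$. Since every real $2p$-form satisfies
$-C\omega^p\le\alpha\le C\omega^p$, the positive currents of mass 1
form a weakly compact set.
\end{remark}

\begin{definition}
For $0\le p\le m$, set
\begin{align*}
M_p(n)&=\sup\bigl\{\Theta\bigl((f^n)^*\omega^p\bigr)\ :\
 \Theta\in\cC_p,\ \Theta(\omega^p)\le1\bigr\},
 &\mu_p&=\lim_n M_p(n)^{1/n},\\
\delta_p(n)&=\int_X(f^n)^*\omega^p\wedge\omega^{m-p},
 &d_p&=\limsup_n\delta_p(n)^{1/n}.
\end{align*}
The first limit exists because $M_p$ is submultiplicative. The numbers
$d_p$ are the {\bf dynamical degrees}. Neither $\mu_p$ nor $d_p$
depends on $\omega$, and $\mu_0=d_0=1$.
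\end{definition}

\begin{definition}
Let $g$ be a semipositive $(1,1)$-form, and $|v|_g^2=g(v,Iv)$. An
$r$-form $\beta$ is {\bf $K$-bounded by $g$} if
$|\beta(v_1,\dots,v_r)|\le K|v_1|_g\cdots|v_r|_g$ for all
$v_1,\dots,v_r$.
\end{definition}

\begin{claim}\label{linalg}
Let $(\Pi,\omega)$ be a Hermitian vector space of dimension $q$, and
$g$ a semipositive form on it with eigenvalues $s_1\ge\dots\ge s_q$.
Put $e_0=1$ and $e_k=s_1\cdots s_k$. Then
\[
\tbinom qk^{-1}e_k\,\omega^q\le g^k\wedge\omega^{q-k}\le e_k\,\omega^q .
\]
If $\beta$ is $K$-bounded by $g$, then $|\beta|_\omega\le CKe_k$ when
$\deg\beta=2k$, and $|\beta|_\omega\le CK\sqrt{e_{k-1}e_k}$ when
$\deg\beta=2k-1$. Here $C$ depends only on $q$.
\end{claim}

\pf Diagonalize $g$. The quotient $g^k\wedge\omega^{q-k}/\omega^q$ is
the average of the products of $k$ eigenvalues. There is an
orthonormal real basis with $g$-lengths
$\sqrt{s_1},\sqrt{s_1},\dots,\sqrt{s_q},\sqrt{s_q}$. The product of the
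$2k$ largest lengths is $e_k$, and the product of the $2k-1$ largest is
$\sqrt{e_{k-1}e_k}$.\epf

We need two results from smooth dynamics. Both hold for any $C^\infty$
self-map of a compact Riemannian manifold.

\begin{theorem}\label{kozlovski}
(Kozlovski) Let $(Df^n)^\wedge$ be the map induced by the differential
on the full exterior algebra of the tangent space. Then
\[
h=\lim_{n\to\infty}\frac1n\log\int_X\|(Df^n)^\wedge\|\,d\mathrm{vol}.
\]
\end{theorem}

\pf \cite{Ko}.\epf

\begin{theorem}\label{yomdin}
(Yomdin) For each $\tau>0$ there is a constant $C$ with the following
property. For every $n$, the manifold $X$ is covered by the images of
at most $Ce^{(h+\tau)n}$ maps $\sigma:[0,1]^{\dim_\R X}\to X$ such that
$f^j\circ\sigma$ is 1-Lipschitz for all $0\le j\le n$.
\end{theorem}

\pf This is the reparametrization theorem of \cite{Yo}; see also
\cite{Gr2} and \cite{Bu}. It is usually stated for a single Bowen ball
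of sufficiently small radius, with $Ce^{\tau n/2}$ maps. By the
definition of entropy, $Ce^{(h+\tau/2)n}$ such balls cover $X$.\epf

\begin{corollary}\label{smooth}
We have:
\begin{description}
\item[(i)] $e^h=\max_p d_p$.
\item[(ii)] For each $\tau>0$ there is $C$ such that, for all $n$ and
all $0<\epsilon\le1$, one can find a set $E\subset X$ with
$\#E\le C\epsilon^{-2m}e^{(h+\tau)n}$ and the following property. For
every $y\in X$ there is $x\in E$ with $\dist(f^jx,f^jy)\le\epsilon$
for all $0\le j\le n$.
\end{description}
\end{corollary}

\pf For $g=(f^n)^*\omega$, the singular values of $Df^n$ are the
numbers $\sqrt{s_i}$, each taken twice. Thus
$\|(Df^n)^\wedge\|=\max_ke_k$, and (i) follows from Theorem
\ref{kozlovski} and Claim \ref{linalg}. For (ii), take the images of
an $\epsilon$-net of the cube under the maps of Theorem
\ref{yomdin}.\epf

\subsection{Construction of eigencurrents}

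\begin{lemma}\label{average}
Let $S$ be a positive current of bidimension $(p,p)$. Put
$a_n=S((f^n)^*\omega^p)$ and $c=\limsup a_n^{1/n}$. Suppose that $c>0$,
and that
\[
\limsup_n\bigl|S\bigl(d(f^n)^*\eta\bigr)\bigr|^{1/n}<c
\]
for every $(2p-1)$-form $\eta$. Then there is $\Theta\in\cC_p$ of mass
1 with $f_*\Theta=c\,\Theta$.
\end{lemma}

\pf We use Patterson's weights (\cite{Pa}). There is an increasing
sequence $u_n>0$ with $u_{n+1}/u_n\to1$ and
$\sum u_nc^{-n}a_n=\infty$. Indeed, let $u_n$ grow by the factor
$e^{1/i}$ at each step until $u_nc^{-n}a_n\ge1$. This happens
eventually, by the definition of $c$. Then replace $i$ by $i+1$ and
continue.

Put $w_n=u_nc^{-n}$. For $0<s<1$, the sum $Z(s)=\sum s^nw_na_n$ is
finite, and it tends to infinity as $s\to1$. The currents
\[
\Theta_s=\frac1{Z(s)}\sum_{n\ge0}s^nw_n\,(f^n)_*S
\]
are positive, of mass 1. Let $\Theta$ be a weak limit along a sequence
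$s\to1$. Any fixed finite set of terms contributes nothing to the
limit. Since $w_{n-1}/w_n\to c$ and
$|S((f^n)^*\alpha)|\le C_\alpha a_n$, we get $f_*\Theta=c\,\Theta$.
Finally, the series $\sum w_n|S(d(f^n)^*\eta)|$ converges, so
$\Theta(d\eta)=0$.\epf

\begin{proposition}\label{eigen}
The map $f_*$ has eigenvectors in $\cC_p$ with the following
eigenvalues.
\begin{description}
\item[(i)] $\mu_p$, provided that $\mu_p>0$. No eigenvalue is larger.
\item[(ii)] $d_p$, provided that $p\ge1$ and $d_p>d_{p-1}$.
\end{description}
\end{proposition}

\noindent{\bf Proof of (i):} Choose $\Theta_n\in\cC_p$ of mass at most
1 which realizes $M_p(n)$, and let $S=\sum_{n\ge1} n^{-2}\Theta_n$.
This current is closed, and $n^{-2}M_p(n)\le a_n\le2M_p(n)$. Lemma
\ref{average} applies with $c=\mu_p$. Conversely, any eigenvalue $c$
satisfies $c^n\le M_p(n)$.

\medskip
\noindent{\bf Proof of (ii):} Take
$S(\alpha)=\int_X\alpha\wedge\omega^{m-p}$, so that $c=d_p$. For a
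$(2p-1)$-form $\eta$, the pullback $(f^n)^*\eta$ is $C$-bounded by
$(f^n)^*\omega$, uniformly in $n$. By Stokes' theorem, Claim
\ref{linalg} and the Cauchy--Schwarz inequality,
\[
\bigl|S\bigl(d(f^n)^*\eta\bigr)\bigr|
=\Bigl|\int_X(f^n)^*\eta\wedge d(\omega^{m-p})\Bigr|
\le C\sqrt{\delta_{p-1}(n)\,\delta_p(n)} .
\]
As $\sqrt{d_{p-1}d_p}<d_p$, Lemma \ref{average} applies.\epf

\subsection{Yomdin's inequality for closed currents}

\begin{theorem}\label{yomdincurrents}
For every $p$, one has $\mu_p\le e^h$.
\end{theorem}

\noindent{\bf Proof. Step 1:} We may assume that $p\ge1$. Using a
finite atlas, choose $0<r\le1$, $b\ge1$ and, for each $x\in X$,
holomorphic coordinates $z_x$ on the ball $B(x,r)$ such that
\[
b^{-1}\dist(x,y)\le|z_x(y)|\le b\dist(x,y),\qquad
b^{-1}\omega\le dd^c|z_x|^2\le b\,\omega .
\]
Let $\Lambda\ge2$ be a Lipschitz constant of $f$. Fix an integer
$k\ge1$, and put $R_j=b+k+1-j$ for $0\le j\le k$. For $N\ge1$, set
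\[
F=f^N,\qquad \epsilon=\frac{r}{2bR_0\Lambda^N}.
\]
Fix $\Theta\in\cC_p$ of mass at most 1, and a point $x\in X$. In Steps
1 and 2 the constants may depend on $k$, but not on $N$, $\Theta$ or
$x$.

For $0\le i\le k$, let $x_i=F^i(x)$ and
$P_i=\epsilon^{-1}z_{x_i}\circ F^i$. This is a holomorphic map to
$\C^m$, defined on the preimage of $B(x_i,r)$ under $F^i$. Let $U_j$
be the open set where $P_0,\dots,P_j$ are all defined and have norm
less than $R_j$. On $U_j$ consider the closed semipositive form
\[
\gamma_j=\sum_{i=0}^jdd^c|P_i|^2 .
\]
If $j<k$ and $y\in U_j$, then $\dist(F^jy,x_j)<bR_0\epsilon$, hence
$\dist(F^{j+1}y,x_{j+1})<r/2$. Therefore $P_{j+1}$ is defined on the
whole of $U_j$, and $|P_{j+1}|\le C\Lambda^N$ there.

\medskip
\noindent{\bf Step 2:} We claim that
\begin{equation}\label{step}
\int_{U_{j+1}}\Theta\wedge\gamma_{j+1}^p
\le CN^p\int_{U_j}\Theta\wedge\gamma_j^p .
\end{equation}
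The function $v=\log(1+|P_{j+1}|^2)$ is plurisubharmonic on $U_j$, and
$0\le v\le CN$. Fix a smooth function $\rho:\C^m\to[0,1]$ which equals
1 for $|z|\le R_j-1$ and vanishes for $|z|\ge R_j-\frac12$. Put
$\chi=\prod_{i\le j}\rho(P_i)$. The support of $\chi$ is compact in
$U_j$, because each set $\{|z_{x_i}|\le(R_j-\frac12)\epsilon\}$ is
compact in $B(x_i,r)$. Also, $\chi=1$ on $U_{j+1}$. Since $\chi$ is a
fixed smooth function of $P_0,\dots,P_j$, we have
$dd^c(\chi^{2l})\le C\chi^{2l-2}\gamma_j$ for $1\le l\le p$. Let
\[
J_l=\int_{U_j}\chi^{2l}\,\Theta\wedge(dd^cv)^l\wedge\gamma_j^{p-l},
\]
where $\chi^0=1$. The current $\Theta$ is closed, so we may integrate
by parts:
\[
J_l=\int_{U_j}v\,dd^c(\chi^{2l})\wedge\Theta\wedge(dd^cv)^{l-1}
\wedge\gamma_j^{p-l}\le CN\,J_{l-1}.
\]
Thus $J_l\le CN^pJ_0$ for all $l\le p$. On $U_{j+1}$ we have
$|P_{j+1}|<R_0$, hence $\gamma_{j+1}\le C(\gamma_j+dd^cv)$. This proves
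\eqref{step}.

Now $(F^k)^*\omega\le b\epsilon^2\gamma_k$ on $U_k$, and
$\epsilon^2\gamma_0\le b\,\omega$ on $U_0$. Applying \eqref{step} $k$
times, we find
\begin{equation}\label{local}
\int_{U_k}\Theta\wedge(f^{kN})^*\omega^p\le CN^{pk}.
\end{equation}

\medskip
\noindent{\bf Step 3:} As $R_k>b$, the set $U_k$ contains every point
whose orbit stays within $\epsilon$ of the orbit of $x$ up to time
$kN$. Let $x$ run over the set $E$ of Corollary \ref{smooth} (ii), with
$n=kN$. The corresponding sets $U_k$ cover $X$, and \eqref{local} gives
\[
M_p(kN)\le C_{k,\tau}\,N^{pk}\Lambda^{2mN}e^{(h+\tau)kN}.
\]
Letting $N\to\infty$, we obtain $\mu_p\le\Lambda^{2m/k}e^{h+\tau}$. It
remains to let $k\to\infty$ and $\tau\to0$.\epf

\begin{corollary}\label{formula}
One has $e^h=\max_p\mu_p$, and this number is the largest eigenvalue of
$f_*$ on closed positive currents.
\end{corollary}

\pf By Corollary \ref{smooth} (i), there is a smallest $p$ with
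$d_p=e^h$. If $p=0$, then $e^h=1=\mu_0$. Otherwise $d_p>d_{p-1}$, and
$\mu_p\ge e^h$ by Proposition \ref{eigen}. The opposite inequality is
Theorem \ref{yomdincurrents}. The last assertion follows from
Proposition \ref{eigen} (i).\epf

\section{Currents of bidimension $(1,1)$ control the entropy}

\subsection{Hermitian forms with a bounded primitive}

The next estimate takes the place of the Khovanskii--Teissier
inequalities. Its first step, the positivity of the powers of a taming
form, is familiar from Hermitian symplectic geometry (see e.g.\
\cite{DP}).

\begin{proposition}\label{primitive}
For every $K\ge1$ there is a constant $C=C(X,\omega,K)$ with the
following property. Let $g$ be a Hermitian form and $\xi$ a real 1-form
such that
\[
\omega\le g\le K\omega+d\xi,
\]
and suppose that $\xi$ and $d\xi$ are $K$-bounded by $g$. Then
$\Theta(g^p)\le C\,\Theta(\omega^p)$ for all $p$ and all
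$\Theta\in\cC_p$.
\end{proposition}

\noindent{\bf Proof. Step 1:} Write
$\Omega:=K\omega+d\xi=G+\sigma+\bar\sigma$, where $G\ge g$ has type
$(1,1)$ and $\sigma$ has type $(2,0)$. Fix $1\le k\le p$. The
$(p,p)$-part of $\Omega^k\wedge\omega^{p-k}$ is
\[
\sum_{0\le j\le k/2}\frac{k!}{j!\,j!\,(k-2j)!}\;
\sigma^j\wedge\bar\sigma^j\wedge G^{k-2j}\wedge\omega^{p-k}.
\]
Since $\sigma^j$ has type $(2j,0)$, the form
$\sigma^j\wedge\bar\sigma^j$ is non-negative on complex $2j$-planes.
Non-negativity survives multiplication by positive $(1,1)$-forms.
Keeping only the term $j=0$, we get
\begin{equation}\label{tame}
g^k\wedge\omega^{p-k}\le\Omega^k\wedge\omega^{p-k}.
\end{equation}

\medskip
\noindent{\bf Step 2:} Let $P=\Omega^{k-1}\wedge\omega^{p-k}$. Then
\begin{equation}\label{stokes}
\Omega^k\wedge\omega^{p-k}=d(\xi\wedge P)+\beta,\qquad
\beta:=K\omega\wedge P+\xi\wedge dP .
\end{equation}
The form $\Omega$ is $2K$-bounded by $g$, whereas its differential
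$d\Omega=K\,d\omega$ is bounded by $\omega$. Therefore $\beta$ is a sum
of at most three terms $\beta'\wedge\beta''$, where $\beta''$ is
$C$-bounded by $\omega$ and $\beta'$ is one of
\[
\Omega^{k-1},\qquad \xi\wedge\Omega^{k-1},\qquad
\xi\wedge\Omega^{k-2}\ \ (\text{if }k\ge2).
\]
Each of these is $C$-bounded by $g$ and has degree at most $2k-1$.

Restrict to a complex $p$-plane $\Pi$, and apply Claim \ref{linalg} to
$g|_\Pi$. All its eigenvalues are at least 1, so the bound for degree
$2k-1$ also holds in lower degrees. We obtain
$\beta|_\Pi\le C\sqrt{e_{k-1}e_k}\,\omega^p|_\Pi$. By the inequality of
arithmetic and geometric means and Claim \ref{linalg} again,
\begin{equation}\label{error}
\beta\le\tfrac12\,g^k\wedge\omega^{p-k}
+C\,g^{k-1}\wedge\omega^{p-k+1}.
\end{equation}

\medskip
\noindent{\bf Step 3:} Put $V_k=\Theta(g^k\wedge\omega^{p-k})$. As
$\Theta$ is closed and positive, \eqref{tame}, \eqref{stokes} and
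\eqref{error} give $V_k\le\frac12V_k+CV_{k-1}$. Hence
$V_p\le(2C)^pV_0$.\epf

\subsection{Weighted sums of pullbacks}

The following duality goes back to \cite{Su} and \cite{HL}. We include
the short proof.

\begin{lemma}\label{duality}
Let $\alpha$ be a real $(1,1)$-form with $\Theta(\alpha)>0$ for all
non-zero $\Theta\in\cC_1$. Then $\alpha+(d\eta)^{1,1}$ is a Hermitian
form for some smooth real 1-form $\eta$.
\end{lemma}

\pf Otherwise the affine space of all forms $\alpha+(d\eta)^{1,1}$ is
disjoint from the open convex cone of positive definite forms, inside
the Banach space of continuous real $(1,1)$-forms. The Hahn--Banach
theorem gives a non-zero functional $\Theta$ which is non-negative on
the cone and non-positive on the affine space. It vanishes on every
$(d\eta)^{1,1}$. Thus $\Theta\in\cC_1$ and $\Theta(\alpha)\le0$, a
contradiction.\epf

\begin{theorem}\label{power}
For every $p$, one has $\mu_p\le\max(1,\mu_1)^p$.
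\end{theorem}

\pf Let $L>\max(1,\mu_1)$. Choose $N$ with $M_1(N)<L^N/2$, and put
$F=f^N$, $Q=L^N>1$. Lemma \ref{duality}, applied to
$\frac Q2\omega-F^*\omega$, gives a 1-form $\eta$ with
\begin{equation}\label{one}
F^*\omega\le\tfrac Q2\,\omega+d\eta .
\end{equation}
For $n\ge1$, define
\[
g=\sum_{j=0}^nQ^{-j}(F^j)^*\omega,\qquad
\xi=2\sum_{j=0}^{n-1}Q^{-j-1}(F^j)^*\eta .
\]
Pull \eqref{one} back by $F^j$, multiply by $Q^{-j-1}$, and sum over
$0\le j<n$. This gives $g-\omega\le\frac12g+\frac12d\xi$, so that
\[
\omega\le g\le2\omega+d\xi .
\]
By the Cauchy--Schwarz inequality,
\begin{align*}
|\xi(v)|&\le C\sum_{j<n}Q^{-j}|DF^jv|_\omega
 \le C\Bigl(\sum_{j\ge0}Q^{-j}\Bigr)^{1/2}|v|_g,\\
|d\xi(v,w)|&\le C\sum_{j<n}Q^{-j}|DF^jv|_\omega\,|DF^jw|_\omega
 \le C\,|v|_g|w|_g .
\end{align*}
The constants do not depend on $n$. Proposition \ref{primitive} now
shows that every $\Theta\in\cC_p$ satisfies
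\[
\Theta\bigl((F^n)^*\omega^p\bigr)\le Q^{pn}\,\Theta(g^p)
\le CQ^{pn}\,\Theta(\omega^p).
\]
Therefore $M_p(nN)\le CL^{pnN}$ for all $n$, and $\mu_p\le L^p$.\epf

\begin{corollary}\label{curves}
One has $\log^+\mu_1\le h\le m\log^+\mu_1$. If $h>0$, then
$\mu_1\ge e^{h/m}$, and $\mu_1$ is an eigenvalue of $f_*$ on $\cC_1$.
\end{corollary}

\pf Combine Corollary \ref{formula}, Theorem \ref{power} and
Proposition \ref{eigen} (i).\epf

\section{Entropy on pluriclosed and plurinegative manifolds}

The space $H^{p,p}_A(X)$ is finite-dimensional, and integration makes
it dual to the Bott--Chern cohomology of bidegree $(m-p,m-p)$
(\cite{Sc}). In particular, an Aeppli class is determined by its
integrals against finitely many smooth closed forms. Recall that
$\lambda_p$ is the spectral radius of $f^*$ on $H_A^{p,p}(X)$.

\begin{proposition}\label{aeppli}
One always has $\lambda_p\le d_p$. If $X$ admits a Hermitian form
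$\gamma$ with $dd^c(\gamma^p)=0$, then also $\mu_p\le\lambda_p$.
\end{proposition}

\pf For a fixed $(p,p)$-form $\alpha$, Claim \ref{linalg} bounds the
$L^1$-norm of $(f^n)^*\alpha$ by $C\delta_p(n)$. When $dd^c\alpha=0$,
the same bound follows for the Aeppli class. Hence $\lambda_p\le d_p$.

For the second assertion we may assume that $\mu_p>0$. Take a non-zero
$\Theta\in\cC_p$ with $f_*\Theta=\mu_p\Theta$. It vanishes on the
$(p,p)$-parts of exact forms, so it defines a linear functional on
$H_A^{p,p}(X)$. This functional is non-zero, because
$\Theta(\gamma^p)>0$. Thus $\mu_p$ is an eigenvalue of the transpose of
$f^*$.\epf

\begin{corollary}\label{skt}
Suppose that $X$ has a pluriclosed metric. Then
$\log^+\lambda_1\le h\le m\log^+\lambda_1$. If $m\le3$, then
$e^h=\max_p\lambda_p$.
\end{corollary}

\pf By Proposition \ref{aeppli} and Corollary \ref{smooth} (i), we have
$\mu_1\le\lambda_1\le d_1\le e^h$. Together with Corollary
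\ref{curves}, this gives both inequalities.

The hypothesis of Proposition \ref{aeppli} is trivial for $p=0$ and
$p=m$. For $p=m-1$ it holds on every compact complex manifold, by
Gauduchon's theorem (\cite{Ga}). When $m\le3$, it therefore holds for
all $p$, and
$e^h=\max\mu_p\le\max\lambda_p\le\max d_p=e^h$.\epf

Homotopic maps need not act in the same way on Aeppli cohomology, so
flows require one more argument. The following claim is the
computation of \cite{Ve}, with a closed current in place of a compact
curve.

\begin{claim}\label{superharmonic}
Suppose that $\omega$ is plurinegative. Let $\varphi_t$, $t\in\C$, be
the flow of a holomorphic vector field, and let $\Theta\in\cC_1$. Then
$u(t)=\Theta(\varphi_t^*\omega)$ is constant.
\end{claim}

\pf Let $\Phi:X\times\C\to X$ be the flow, and $\pi_X$, $\pi_\C$ the
two projections. Then
$u=(\pi_\C)_*(\pi_X^*\Theta\wedge\Phi^*\omega)$. The current
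$\pi_X^*\Theta$ is closed and positive, of bidimension $(2,2)$. Hence
\[
dd^cu=(\pi_\C)_*\bigl(\pi_X^*\Theta\wedge\Phi^*dd^c\omega\bigr)\le0 .
\]
Thus $u$ is a non-negative superharmonic function on $\C$, and all such
functions are constant.\epf

\begin{corollary}\label{flows}
If $X$ has a plurinegative metric, then $h(f)=0$ for every
$f\in\Aut^0(X)$.
\end{corollary}

\pf By the Bochner--Montgomery theorem (\cite{BM}), $\Aut^0(X)$ is a
connected complex Lie group, generated by the flows of holomorphic
vector fields. By Claim \ref{superharmonic}, it preserves the mass of
each current in $\cC_1$. Therefore $\mu_1\le1$, and $h(f)=0$ by
Corollary \ref{curves}.\epf

\end{document}
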